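\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{hyperref}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{uw}[df]{Remark}
\newtheorem{ex}[df]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\title{On light and mild mixing for smooth flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every smooth area-preserving flow on a closed connected surface, with a non-empty finite set of fixed points and with non-degenerate or analytic saddles, is lightly mixing, and hence mildly mixing, on each ergodic component of positive area. A single flat fixed point may destroy even weak mixing. We also show that von Neumann flows over all ergodic interval exchange transformations are mildly mixing.
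\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}
We study how much mixing is forced on an area-preserving flow by the presence of a fixed point. Let $M$ be a closed connected surface and let $\mathcal{T}=\{T_t\}_{t\in\R}$ be a $C^\infty$ flow on $M$ which preserves a probability measure $\mu$ with smooth positive density. Locally such a flow has a Hamiltonian $H$. A fixed point is a \emph{saddle} if it is not a local extremum of $H$. We say that it is \emph{of analytic type} if $H$ is real-analytic in some $C^\infty$ chart around it; nothing is required of the area form in this chart. All non-degenerate fixed points are of analytic type, and so are all critical points of finite multiplicity (see~\cite{AGV}). By an \emph{ergodic component} we mean an invariant set of positive measure on which the flow is ergodic.

Kanigowski and Ku\l{}aga-Przymus~\cite{KK} raised the question whether minimal flows with non-degenerate saddles are mildly mixing. They answered it for flows of bounded type, which form a set of measure zero. We answer it for all ergodic flows, and with a stronger conclusion.

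\begin{tw}\label{tw:main}
Suppose that $\mathcal{T}$ has at least one and at most finitely many fixed points, and that its saddles are of analytic type. Then $\mathcal{T}$ is lightly mixing on each ergodic component $E$, that is,
\begin{equation*}
\liminf_{t\to\infty}\mu(A\cap T_{-t}B)>0\quad\text{for all }A,B\subset E\text{ of positive measure.}
\end{equation*}
In particular $\mathcal{T}|_E$ is mildly mixing. Moreover, no non-trivial factor of $\mathcal{T}|_E$ is partially rigid.
\end{tw}

There is no Diophantine condition here, saddle connections are allowed, and $M$ need not be orientable. Almost every point with a non-closed orbit lies in one of finitely many ergodic components~\cite{Ka73}. Light mixing implies that for \emph{every} sequence $t_n\to\infty$, almost every point of $E$ visits a given subset of positive measure at infinitely many of the times $t_n$.

Let us recall what was known. Mixing was proved by Kochergin~\cite{Ko} for a class of flows with degenerate saddles. It also holds for typical flows with asymmetric logarithmic singularities~\cite{SK,Ul07,Ra}. Typical minimal flows with non-degenerate saddles are weakly mixing and not mixing, by theorems of Ulcigrai~\cite{Ul09,Ul11}, and they have singular spectrum~\cite{FKU}. Both typical mixing and its typical absence have exceptions~\cite{FKZ,CW}. Ku\l{}aga~\cite{Ku} proved the absence of partial rigidity when the first return map has balanced partition lengths. In~\cite{KK} this was combined with a version of Ratner's property to obtain mild mixing for the same flows.

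The result closest to ours is the recent theorem of Kanigowski, Okunev and Zelada~\cite{KOZ}. They prove \emph{weak} mixing, with no Diophantine condition, for flows on orientable surfaces which are analytic at the saddles in area-preserving coordinates. Theorem~\ref{tw:main} moves this conclusion two steps to the left in the hierarchy
\begin{equation*}
\text{mixing}\Rightarrow\text{partial mixing}\Rightarrow\text{light mixing}\Rightarrow\text{mild mixing}\Rightarrow\text{weak mixing}.
\end{equation*}
A third step is impossible (Example~\ref{ex:partial}). As far as we know, light mixing had not been established for any non-mixing smooth flow on a surface; for a rank one transformation which is lightly but not partially mixing see~\cite{FK}. Some assumption on the saddles is necessary, both in Theorem~\ref{tw:main} and in~\cite{KOZ}.

\begin{tw}\label{tw:flat}
There is an ergodic area-preserving $C^\infty$ flow on the two-dimensional torus which has exactly one fixed point and is not weakly mixing.
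\end{tw}

A part of our method also applies to the flows introduced by von Neumann~\cite{vN}, who showed that they are weakly mixing over every irrational rotation. Fr\k{a}czek and Lema\'nczyk~\cite{FL06} proved that they are never partially rigid, and that they are mildly mixing if the rotation number has bounded partial quotients. We remove this restriction.

\begin{tw}\label{tw:vN}
Let $T$ be an ergodic interval exchange transformation, for instance any irrational rotation. Let $f$ be piecewise absolutely continuous with $\inf f>0$ and $\int f'\neq0$. Then no non-trivial factor of the special flow $T^f$ is partially rigid. In particular $T^f$ is mildly mixing.
\end{tw}

\subsection{Outline of the proof}
We represent the flow as a special flow under a roof function $f$ with finitely many singularities. Our starting point is the key idea of~\cite{Ku}: each Birkhoff sum $f^{(n)}$ is \emph{convex} on its intervals of continuity. In~\cite{Ku} the graphs which cross a thin strip around a level $t$ are divided into those near their minimum, handled by a lower bound on the stretching, and the remaining ones, handled by convexity alone. This shows that little mass lies in the strip.

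We express convexity as a property of distributions. Cut each interval of continuity at the minimum point of $f^{(n)}$. On each of the two pieces, the distribution of $f^{(n)}$ has a density which is positive and decreasing on a half-line. For large $t$, correlations at time $t$ are superpositions of these densities. Hence suitable linear inequalities for the densities pass to every weak limit $V$ of the Koopman operators $U_t$ as $t\to+\infty$. We obtain two inequalities in this way:
\begin{equation*}
\|V(U_s-I)\|\leq C|s|^{1/2},\qquad V\psi\geq\frac1{25}\int_0^\infty e^{-\kappa s}\,VU_{-s}\psi\,ds\quad(\psi\geq0).
\end{equation*}
The first excludes partially rigid factors. The second is an inequality of Harnack type and gives light mixing. The lengths of different intervals are never compared, which is why balanced partition lengths are not needed. Ratner's property is not used either.

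For the second inequality we need a distortion estimate which survives summation. It is provided by the condition $|F'''|\leq C(F'')^{3/2}$, which we borrow from convex optimization, where Nesterov and Nemirovskii~\cite{NN} call it \emph{self-concordance}. The description of weak limits by distributions of Birkhoff sums goes back to~\cite{FL05}, where it is carried out along rigidity times of the base.

\subsection{Organization of the remaining part of the paper}
Section~\ref{se:def} fixes the notation. In Section~\ref{se:rep} we pass to a special flow and find the behaviour of the roof function at its singularities. The two inequalities are proved in Section~\ref{se:limits}, and the first of them is proved for von Neumann flows in Section~\ref{se:vN}. In Section~\ref{se:final} we deduce Theorems~\ref{tw:main} and~\ref{tw:vN}, obtain a corollary on spectral self-similarities, and give the examples, including the proof of Theorem~\ref{tw:flat}.

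\section{Definitions}\label{se:def}

\subsection{Mixing properties and partial rigidity}
Let $\mathcal{T}=\{T_t\}_{t\in\R}$ be a measurable measure-preserving flow on a standard probability space $(X,\mathcal{B},\mu)$.

\begin{df}
The flow is \emph{lightly mixing} if $\liminf_{t\to\infty}\mu(A\cap T_{-t}B)>0$ whenever $\mu(A)\mu(B)>0$. It is \emph{partially mixing} if this lower limit is at least $u\mu(A)\mu(B)$ for some $u>0$ independent of $A$ and $B$.
\end{df}

\begin{df}
A factor $\mathcal{A}\subset\mathcal{B}$ is \emph{partially rigid} if there are $u>0$ and $t_n\to+\infty$ with $\liminf_n\mu(A\cap T_{-t_n}A)\geq u\mu(A)$ for all $A\in\mathcal{A}$. It is \emph{rigid} if one can take $u=1$. The flow is \emph{mildly mixing}~\cite{FW} if it has no non-trivial rigid factor.
\end{df}

Taking $B=X\setminus A$ we see that light mixing implies mild mixing.

\subsection{Weak limits and joinings}
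Put $U_t\psi=\psi\circ T_t$ for $\psi\in L^2(X,\mu)$. A \emph{weak limit} of the flow is an operator $V$ such that $U_{t_n}\to V$ in the weak operator topology for some $t_n\to+\infty$. Every sequence $t_n\to+\infty$ has a subsequence along which such a limit exists. A weak limit is a Markov operator commuting with the flow. It determines a \emph{self-joining} $\lambda$, that is, a $\{T_t\times T_t\}$-invariant measure on $X\times X$ with both marginals equal to $\mu$, by the formula $\lambda(A\times B)=\langle V\one_B,\one_A\rangle$. If $E$ is an invariant set, then $V$ preserves $L^2(E)$ and $V\one_E=\one_E$. We write $\|\cdot\|_E$ for the operator norm on $L^2(E)$.

\subsection{Interval exchange transformations on the circle}
Let $m$ be Lebesgue measure on $\T=\R/\mathbb{Z}$. An \emph{interval exchange transformation on the circle} (IETC) is a right-continuous bijection $T$ of $\T$, given together with a non-empty finite set $D$, such that $T$ is a translation on each component of $\T\setminus D$. An interval exchange transformation of $[0,1)$ is an IETC with $0\in D$. We put
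\begin{equation*}
d(x)=\operatorname{dist}(x,D),\qquad D_n=\bigcup_{0\leq k<n}T^{-k}D.
\end{equation*}
Let $\mathcal{P}_n$ be the family of components of $\T\setminus D_n$ and let $\ell_n$ be the largest of their lengths. The maps $T,\dots,T^n$ are translations on each $J\in\mathcal{P}_n$.

\begin{uw}\label{uw:mesh}
If $T$ has no periodic points, then $\ell_n\to0$. Otherwise the complement of the closure of $\bigcup_nD_n$ is non-empty. Its components of maximal length are finite in number and $T$ permutes them by translations, so their points are periodic.
\end{uw}

\subsection{Special flows}\label{se:special}
A \emph{roof function} is an integrable function $f$, continuous on $\T\setminus D$, with $f_{\min}:=\inf f>0$. We write $\bar f=\int f\,dm$. For any function $g$ and $n\geq0$ we put $g^{(n)}=\sum_{0\leq k<n}g\circ T^k$. The special flow $T^f$ acts on $\{(x,r)\colon0\leq r<f(x)\}$ and preserves the measure $\mu=dx\,dr/\bar f$. For $t\geq0$ it is given by
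\begin{equation*}
T^f_t(x,r)=(T^nx,\,r+t-f^{(n)}(x)),\quad\text{where }f^{(n)}(x)\leq r+t<f^{(n+1)}(x).
\end{equation*}
The set $\Omega=\{(x,r)\colon x\notin D,\ 0<r<f(x)\}$ is open in $\T\times\R$ and has full measure. Put $\Omega_R=\Omega\cap\{r<R\}$.

Let $\mathcal{G}_R$ be the space of continuous functions $G(x,y,v)$ on $\T\times\T\times\R$ which vanish for $|v|\geq R$. For $G\in\mathcal{G}_R$ set
\begin{equation}\label{eq:IG}
I_G(t)=\int_\T\sum_{n\geq0}G\big(x,T^nx,t-f^{(n)}(x)\big)\,dx.
\end{equation}
For each $x$ the sum has at most $1+2R/f_{\min}$ non-zero terms. Let $\Theta\in C_c(\Omega_R\times\Omega_R)$, extended by zero. By the definition of $T^f$, for $t\geq0$ we have
\begin{equation}\label{eq:corr}
\int\Theta(z,T_t^fz)\,d\mu(z)=\frac{I_G(t)}{\bar f},\quad\text{where }G(x,y,v)=\int_\R\Theta\big((x,r),(y,r+v)\big)\,dr.
\end{equation}
Here $G\in\mathcal{G}_R$ and $\|G\|_\infty\leq R\|\Theta\|_\infty$.

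We will use two conditions on the roof function, in which $c_1,c_2,c_3$ are positive constants:
\begin{align}
&f\in C^2(\T\setminus D)\quad\text{and}\quad f''+c_2\geq c_1d^{-2},\tag{C}\label{C}\\
&f\in C^3(\T\setminus D)\quad\text{and}\quad |f'''|\leq c_3(f''+c_2)^{3/2}.\tag{S}\label{S}
\end{align}
Integrating~\eqref{C} twice shows that $f(x)\to+\infty$ as $d(x)\to0$.

\begin{uw}\label{uw:KOZ}
Condition~\eqref{C} is taken from~\cite[Theorem A$'$]{KOZ}, where it is shown to give weak mixing when $T$ is ergodic. There the base is an interval, and no singularity is required at its endpoints. That setting reduces to ours by adding a coboundary. Indeed, $\beta=T^{-1}0$ is a singular point, and we may replace $f$ with $f-g+g\circ T^{-1}$, where $g(\beta+h)=\frac{c_1}2\log\frac1h$ for small $h>0$ and $g$ is cut off smoothly in a small right neighbourhood of $\beta$. The other endpoint is treated in the same way.
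\end{uw}

\section{Representation as a special flow}\label{se:rep}
The representation below is classical for non-degenerate saddles. For analytic saddles a representation with property~\eqref{C} is obtained in~\cite{KOZ}, by resolution of singularities. We need one more derivative and we allow any smooth area form, so we give the argument.

\begin{pr}\label{pr:rep}
Let $\mathcal{T}$ and $E$ be as in Theorem~\ref{tw:main}, with $M$ orientable. Then $\mathcal{T}|_E$ is isomorphic to the restriction to an ergodic component of a special flow $T^f$, where $T$ is an IETC without periodic points and $f$ satisfies~\eqref{C} and~\eqref{S}.
\end{pr}

Let $\omega$ be the area form. Call a smooth function $\tau$ on an interval $(0,h_0)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\tau(h)=\sum_\gamma\Big(A_\gamma+B_\gamma\log\frac1h\Big)h^{-\gamma}+\rho(h),
\end{equation}
where $\gamma$ runs over a finite subset of $[0,1)$ and there is $\varepsilon>0$ such that $d^j\rho/dh^j=O(h^{\varepsilon-j})$ as $h\to0$, for every $j\geq0$. Finite sums of admissible functions are admissible, and so are functions which are smooth up to $h=0$.

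Let $p$ be a saddle and normalize $H(p)=0$. Take a small disc $O$ around $p$ in a chart in which $H$ is analytic. The set $H^{-1}(0)\cap O$ consists of $p$ and finitely many arcs of separatrices, which divide $O$ into hyperbolic sectors. In each sector $\Sigma$ and for small $h>0$, the set $\Sigma\cap\{|H|=h\}$ is a single orbit segment. Fix $\chi\in C_c^\infty(O)$ equal to $1$ near $p$ and let
\begin{equation*}
\tau_\Sigma(h)=\int_{\Sigma\cap\{|H|=h\}}\chi\,dt,
\end{equation*}
where $dt$ is the time along orbits. The next lemma follows from the standard Mellin transform method for Gelfand--Leray integrals (see~\cite[Vol.~II]{AGV}), applied to one sector.

\begin{lm}\label{lm:mellin}
The function $\tau_\Sigma$ is admissible.
\end{lm}
\begin{proof}
The function $\tau_\Sigma$ is smooth on $(0,\infty)$ and vanishes for large $h$. Since the area element is $|dH\,dt|$, for $\operatorname{Re}z\geq1$ we have
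\begin{equation*}
Z(z):=\int_0^\infty h^{z-1}\tau_\Sigma(h)\,dh=\int_\Sigma|H|^{z-1}\chi\,\omega.
\end{equation*}
By resolution of singularities of plane curves there is a proper analytic map $\pi\colon\widetilde O\to O$, a diffeomorphism over $O\setminus\{p\}$, with the following property. Every zero of $H\circ\pi$ is the centre of a square chart $(u,v)$ in which $H\circ\pi=\pm u^kv^l$, with $k\geq1$ and $l\geq0$. Each open quadrant of such a chart either lies in $\pi^{-1}\Sigma$ or is disjoint from it, and the smooth form $\pi^*\omega$ has constant sign on it.

Using a partition of unity, we write $Z$ as the Mellin transform of a function in $C_c^\infty(0,\infty)$ plus finitely many integrals
\begin{equation*}
\int_0^\infty\!\!\int_0^\infty u^{k(z-1)}v^{l(z-1)}\psi(u,v)\,du\,dv,\qquad\psi\in C_c^\infty(\R^2).
\end{equation*}
Apply the identity
\begin{equation*}
\int_0^\infty u^\zeta\psi\,du=\frac{(-1)^N}{(\zeta+1)\cdots(\zeta+N)}\int_0^\infty u^{\zeta+N}\partial_u^N\psi\,du
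\end{equation*}
with $N$ arbitrarily large, in the variable $u$ and, if $l>0$, also in $v$. It shows that $Z$ extends meromorphically to $\mathbb{C}$, with poles of order at most two, all lying in $(-\infty,1)$. It also shows that, uniformly in vertical strips, $Z$ decays faster than any power of $|\operatorname{Im}z|$.

By Mellin inversion, $\tau_\Sigma(h)=\frac1{2\pi i}\int_{\operatorname{Re}z=1}h^{-z}Z(z)\,dz$. Move the contour to $\operatorname{Re}z=-\varepsilon$, where $\varepsilon>0$ is so small that there is no pole in $[-\varepsilon,0)$. The residues give the sum in~\eqref{eq:adm}. The remaining integral is $\rho$, and differentiation under the integral sign gives the bounds on its derivatives.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:rep}]
Fixed points other than saddles are centres, so there are finitely many separatrices. By Mayer's decomposition theorem (see~\cite[Theorem 3.1.7]{NZ} or~\cite[Section 3]{KOZ}), $M$ is a finite union of closed invariant domains of two kinds. Those of the first kind are filled, up to a null set, with closed orbits. In those of the second kind every forward semi-orbit which does not converge to a fixed point is dense. Up to a null set, $E$ lies in a domain $M'$ of the second kind.

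The usual closing construction, applied to a recurrent orbit, gives a smooth simple closed transversal $\Gamma$ in the interior of $M'$. Parametrize $\Gamma$ by the local Hamiltonians and rescale the parameter so that $\Gamma=\T$. Let $D$ be the set of points of $\Gamma$ which never return to $\Gamma$. Each of them is the last intersection of an incoming separatrix with $\Gamma$, so $D$ is finite. If $D$ were empty, the union of the orbits through $\Gamma$ would be compact and open, hence equal to $M$, and there would be no fixed point.

The first return map is injective and is a translation on each component of $\T\setminus D$. It therefore extends to an IETC $T$. A periodic point of $T$ would have a right neighbourhood of periodic points, and this would give closed orbits in $M'$. So $T$ has none. The flow on $M'$ is isomorphic to $T^f$, where $f$ is the first return time. This function is integrable, bounded away from zero and smooth on $\T\setminus D$.

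Fix $\beta\in D$. We consider its right side; the left side is symmetric. As $h\to0^+$, the orbit of $\beta+h$ follows the separatrix of $\beta$ into a sector $\Sigma_1$ and leaves it along an outgoing separatrix. This separatrix either meets $\Gamma$, and then we stop, or leads into a sector $\Sigma_2$, and so on. Each sector determines its predecessor, and the separatrix entering $\Sigma_1$ meets $\Gamma$. Hence no sector is repeated and the chain is finite. Thus $f(\beta+h)$ is the sum of the functions $\tau_{\Sigma_i}(h)$ and of a function which is smooth up to $h=0$. By Lemma~\ref{lm:mellin} it is admissible.

Since $f(\beta+h)\to+\infty$, the leading term in~\eqref{eq:adm} is $Ah^{-\gamma}\log^j\frac1h$ with $A>0$, $j\in\{0,1\}$ and $(\gamma,j)\neq(0,0)$. Put $L(h)=h^{-\gamma}\log^j\frac1h$ if $\gamma>0$, and $L(h)=1$ if $\gamma=0$. Then, for some $A'>0$,
\begin{equation*}
f''(\beta+h)=(A'+o(1))h^{-2}L(h),\qquad f'''(\beta+h)=O(h^{-3}L(h)).
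\end{equation*}
As $L(h)\geq1$ for small $h$, this gives~\eqref{C} and~\eqref{S} near $D$. Away from $D$ they hold by compactness, once $c_2$ and $c_3$ are large enough.
\end{proof}

\section{Weak limits of time automorphisms}\label{se:limits}

\subsection{Main result and outline of the proof}
\begin{tw}\label{tw:limits}
Let $T$ be an IETC without periodic points and let $f$ be a roof function satisfying~\eqref{C}.
\begin{itemize}
\item[(i)] For each ergodic component $E$ of $T^f$ there is $C>0$ such that every weak limit $V$ satisfies
\begin{equation}\label{eq:holder}
\|V(U_s-I)\|_E\leq C|s|^{1/2}\quad\text{for all }s\in\R.
\end{equation}
\item[(ii)] If $f$ also satisfies~\eqref{S}, there is $\kappa>0$ such that every weak limit $V$ satisfies
\begin{equation}\label{eq:harnack}
\int_0^\infty e^{-\kappa s}\langle VU_{-s}\psi,\varphi\rangle\,ds\leq25\,\langle V\psi,\varphi\rangle
\end{equation}
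for all non-negative $\varphi,\psi\in L^2(\mu)$.
\end{itemize}
\end{tw}

The function $f$ itself need not be convex. We first show that its long Birkhoff sums are (Lemmas~\ref{lm:visits} and~\ref{lm:convex}). Then we replace $I_G$ with a superposition of monotone densities (Lemmas~\ref{lm:count} and~\ref{lm:freeze}). Part (i) follows from Lemmas~\ref{lm:shift} and~\ref{lm:norm}. Part (ii) follows from a one-dimensional estimate, Lemma~\ref{lm:harnack}.

\subsection{Technical details}
Unless stated otherwise, $T$ and $f$ are as in Theorem~\ref{tw:limits}.

\begin{lm}\label{lm:visits}
We have $\frac1n\sum_{0\leq k<n}d(T^kx)^{-2}\to\infty$ as $n\to\infty$, uniformly in $x$.
\end{lm}
\begin{proof}
Fix an integer $q\geq2$ and, by Remark~\ref{uw:mesh}, choose $N$ with $\ell_N<1/q$. Divide $\T$ into $q$ half-open arcs of length $1/q$. Let $n>N$. One of these arcs, say $\Delta$, contains $T^jx$ for at least $(n-N)/q$ indices $0\leq j<n-N$.

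The arc $\Delta$ meets $D_N$, so there is a least $k<N$ such that $T^k\Delta$ meets $D$. By the minimality of $k$, the map $T^k$ is a translation on $\Delta$. Hence $d\leq1/q$ on $T^k\Delta$. Each of the above indices $j$ therefore gives a term $d(T^{j+k}x)^{-2}\geq q^2$ with $j+k<n$. The sum is thus at least $q(n-N)$, and $q$ was arbitrary.
\end{proof}

\begin{lm}\label{lm:convex}
There is $n_0$ such that for $n\geq n_0$ and $J\in\mathcal{P}_n$ the function $F=f^{(n)}|_J$ tends to $+\infty$ at both ends of $J$ and
\begin{equation}\label{eq:convex}
F''(x)\geq\frac{c_1}2\operatorname{dist}(x,\partial J)^{-2}.
\end{equation}
If~\eqref{S} holds, then $\sigma=(F'')^{-1/2}$ satisfies $|\sigma'|\leq K:=\sqrt2\,c_3$.
\end{lm}
\begin{proof}
Let $a$ be an end of $J$ and let $k<n$ be least with $T^ka\in D$. Then $T^k$ is a translation both near $a$ and on $J$, so $d(T^kx)\leq\operatorname{dist}(x,a)$ for $x\in J$. In particular $F(x)\to+\infty$ as $x\to a$.

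Put $g=f''+c_2$, so that $g\geq c_1d^{-2}>0$. By Lemma~\ref{lm:visits} there is $n_0$ such that $g^{(n)}\geq2c_2n$ for $n\geq n_0$. Then
\begin{equation*}
F''=g^{(n)}-c_2n\geq\tfrac12g^{(n)}\geq\tfrac{c_1}2(d\circ T^k)^{-2},
\end{equation*}
which gives~\eqref{eq:convex}. Under~\eqref{S},
\begin{equation*}
|F'''|\leq c_3\sum_{0\leq j<n}(g\circ T^j)^{3/2}\leq c_3\big(g^{(n)}\big)^{3/2}\leq c_3(2F'')^{3/2}.
\end{equation*}
It remains to note that $\sigma'=-\frac12F'''(F'')^{-3/2}$.
\end{proof}

For $n\geq n_0$ and $J\in\mathcal{P}_n$, the unique minimum point of $f^{(n)}|_J$ cuts $J$ into two open arcs. We call them \emph{branches of order $n$}. Branches of different orders are regarded as distinct. For a branch $b\subset J$ of order $n$ we use the following notation:
\begin{itemize}
\item $|b|$ is its length, $x_b$ is its midpoint and $y_b=T^nx_b$;
\item $t_b=\min_Jf^{(n)}$;
\item $w_b$ is the density of the image of $m|_b$ under $f^{(n)}$.
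\end{itemize}
Thus $w_b(u)=0$ for $u\leq t_b$, and $w_b(f^{(n)}(x))=1/|(f^{(n)})'(x)|$ for $x\in b$. By convexity, $w_b$ is positive and decreasing on $(t_b,\infty)$.

The second inequality of the next lemma takes the place of the assumption of balanced partition lengths made in~\cite{Ku}.

\begin{lm}\label{lm:count}
For every interval $W\subset\R$ of length $L$ we have
\begin{equation*}
\sum_b\int_Ww_b(u)\,du\leq1+\frac L{f_{\min}}\qquad\text{and}\qquad\sum_{b\colon t_b\in W}|b|\leq1+\frac L{f_{\min}}.
\end{equation*}
\end{lm}
\begin{proof}
For $x\notin\bigcup_nD_n$ let $J_n(x)$ be the element of $\mathcal{P}_n$ containing $x$. Since $J_{n+1}(x)\subset J_n(x)$ and $f^{(n+1)}\geq f^{(n)}+f_{\min}$, each of the two sequences
\begin{equation*}
n\mapsto f^{(n)}(x),\qquad n\mapsto\min_{J_n(x)}f^{(n)}\qquad(n\geq n_0)
\end{equation*}
increases by at least $f_{\min}$ at every step. So each has at most $1+L/f_{\min}$ terms in $W$. Integrating over $x$ gives the two inequalities.
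\end{proof}

For $G\in\mathcal{G}_R$ and $t\in\R$ put
\begin{equation}\label{eq:tilde}
\widetilde I_G(t)=\sum_b\int_\R G(x_b,y_b,v)\,w_b(t-v)\,dv.
\end{equation}
By Lemma~\ref{lm:count}, the series converges absolutely and $\widetilde I_G$ is bounded.

\begin{lm}\label{lm:freeze}
For every $G\in\mathcal{G}_R$ we have $I_G(t)-\widetilde I_G(t)\to0$ as $t\to+\infty$.
\end{lm}
\begin{proof}
A branch $b$ of order $n$ contributes to~\eqref{eq:IG} and to~\eqref{eq:tilde}, respectively,
\begin{equation*}
\int_bG\big(x,T^nx,t-f^{(n)}(x)\big)\,dx\quad\text{and}\quad\int_bG\big(x_b,y_b,t-f^{(n)}(x)\big)\,dx.
\end{equation*}
For $x\in b$, the points $x$ and $T^nx$ are within $\ell_n$ of $x_b$ and $y_b$. Let $\varepsilon>0$. As $G$ is uniformly continuous and $\ell_n\to0$, there is $N\geq n_0$ such that for $n>N$ the two contributions differ by at most $\varepsilon\int_{t-R}^{t+R}w_b$. By Lemma~\ref{lm:count} these errors add up to at most $\varepsilon(1+2R/f_{\min})$. In both expressions, the total contribution of each $n\leq N$ is at most $\|G\|_\infty\,m\{f^{(n)}\geq t-R\}$ in absolute value, and this tends to zero.
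\end{proof}

\begin{lm}\label{lm:shift}
For each $R>0$ there is $C_R$ such that for all $G\in\mathcal{G}_R$ and $0<s\leq1$,
\begin{equation}\label{eq:shift}
\limsup_{t\to+\infty}|I_G(t)-I_G(t-s)|\leq C_R\|G\|_\infty\,s^{1/2}.
\end{equation}
\end{lm}
\begin{proof}
By Lemma~\ref{lm:freeze} we may replace $I_G$ with $\widetilde I_G$. Let $\theta\colon\R\to[0,1]$ be a $1$-Lipschitz function equal to $1$ on $[t-R,t+R]$ and to $0$ outside $[t-R-1,t+R+1]$. Then
\begin{equation*}
|\widetilde I_G(t)-\widetilde I_G(t-s)|\leq\|G\|_\infty\sum_b\int\theta(u)\,|w_b(u)-w_b(u-s)|\,du.
\end{equation*}
Since $w_b$ vanishes up to $t_b$ and decreases afterwards,
\begin{equation*}
|w_b(u)-w_b(u-s)|=2w_b(u)\one_{(t_b,t_b+s]}(u)+w_b(u-s)-w_b(u).
\end{equation*}
Hence the integral corresponding to $b$ equals
\begin{equation}\label{eq:two}
2\int_{t_b}^{t_b+s}\theta(u)w_b(u)\,du+\int\big(\theta(u+s)-\theta(u)\big)w_b(u)\,du.
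\end{equation}
Put $W=[t-R-2,t+R+1]$. The second term of~\eqref{eq:two} is at most $s\int_Ww_b$. The first term vanishes unless $t_b\in W$.

To estimate the first term, let $n$ be the order of $b$ and let $x_0$ be the end of $b$ at which $f^{(n)}$ is minimal. By~\eqref{eq:convex}, $(f^{(n)})''\geq c_1/(2|b|^2)$ on $b$. Therefore $f^{(n)}(x)-t_b\geq c_1|x-x_0|^2/(4|b|^2)$, where $|x-x_0|$ is measured along $b$. It follows that
\begin{equation*}
\int_{t_b}^{t_b+s}w_b(u)\,du=m\{x\in b\colon f^{(n)}(x)\leq t_b+s\}\leq2|b|\sqrt{s/c_1}.
\end{equation*}
By the two inequalities of Lemma~\ref{lm:count}, the sum of~\eqref{eq:two} over all branches is at most $(4\sqrt{s/c_1}+s)(1+(2R+3)/f_{\min})$.
\end{proof}

\begin{lm}\label{lm:norm}
Let $T$ be any IETC and $f$ any roof function for which the conclusion of Lemma~\ref{lm:shift} holds. Then the conclusion of Theorem~\ref{tw:limits}\,(i) holds for $T^f$.
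\end{lm}
\begin{proof}
Choose $R$ with $\mu(E\setminus\Omega_R)\leq\mu(E)/4$. Let $U_{t_n}\to V$ and $0<s\leq1$. Denote by $\lambda$ and $\lambda_s$ the joinings corresponding to $V$ and to $VU_{-s}=\lim U_{t_n-s}$. Every $\Theta\in C_c(\Omega\times\Omega)$ is a uniform limit of finite sums of product functions. Hence
\begin{equation*}
\int\Theta(z,T^f_{t_n}z)\,d\mu(z)\to\int\Theta\,d\lambda,\qquad\int\Theta(z,T^f_{t_n-s}z)\,d\mu(z)\to\int\Theta\,d\lambda_s.
\end{equation*}
Let $\nu=|\lambda-\lambda_s|$ be the total variation measure. Use~\eqref{eq:corr} and~\eqref{eq:shift}, and take the supremum over $\Theta\in C_c(\Omega_R\times\Omega_R)$ with $|\Theta|\leq1$. This gives
\begin{equation*}
\nu(\Omega_R\times\Omega_R)\leq RC_R\,s^{1/2}/\bar f.
\end{equation*}
The measure $\nu$ is invariant under $T^f_t\times T^f_t$, and $\nu\leq\lambda+\lambda_s$. So both marginals of $\nu|_{E\times E}$ are invariant and absolutely continuous. By ergodicity both are equal to $a\mu|_E$, where $a=\nu(E\times E)/\mu(E)$. Consequently
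\begin{equation*}
a\mu(E)\leq\nu(\Omega_R\times\Omega_R)+2a\mu(E\setminus\Omega_R)\leq RC_R\,s^{1/2}/\bar f+\tfrac12a\mu(E).
\end{equation*}
Thus $a\leq Cs^{1/2}$, with $C$ independent of $V$ and $s$. For $\varphi,\psi\in L^2(E)$ the Cauchy--Schwarz inequality now gives
\begin{equation*}
|\langle V(I-U_{-s})\psi,\varphi\rangle|\leq\int_{E\times E}|\varphi(z)||\psi(z')|\,d\nu(z,z')\leq a\|\varphi\|_2\|\psi\|_2.
\end{equation*}
Since $V(U_s-I)=V(I-U_{-s})U_s$, this proves~\eqref{eq:holder} for $|s|\leq1$. For $|s|>1$ it suffices to take $C\geq2$.
\end{proof}

\begin{lm}\label{lm:harnack}
Assume~\eqref{S} and put $\kappa=2K^2+1$. Then for every branch $b$ and every $u\in\R$,
\begin{equation*}
\int_0^\infty e^{-\kappa s}w_b(u-s)\,ds\leq25\,w_b(u).
\end{equation*}
\end{lm}
\begin{proof}
Let $F$ be the Birkhoff sum corresponding to $b$. After subtracting a constant from $F$ and, if necessary, reflecting the variable $x$, we may assume that $t_b=0$ and that $F$ increases on $b$. Write $w=w_b$. Both sides vanish for $u\leq0$, so let $u>0$.

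Let $\sigma=(F'')^{-1/2}$ and regard $p=F'\sigma>0$ as a function of $u=F(x)$. Then $p(u)\to0$ as $u\to0^+$. By Lemma~\ref{lm:convex},
\begin{equation}\label{eq:ode}
-\frac d{du}\log w=\frac{F''}{(F')^2}=\frac1{p^2},\qquad\frac{dp}{du}=\frac1p+\sigma'(x)\geq\frac1p-K.
\end{equation}
Consider $Q(u)=p^2+2Kup-2u$. From~\eqref{eq:ode},
\begin{equation*}
\frac{dQ}{du}=2(p+Ku)\frac{dp}{du}+2Kp-2\geq2Ku\Big(\frac1p-K\Big).
\end{equation*}
Wherever $Q<0$ we have $Kp<1$, and hence $dQ/du>0$. Since $Q(u)\to0$ as $u\to0^+$, it follows that $Q\geq0$ everywhere. Dividing by $2up^2$ we get $\frac1p(\frac1p-K)\leq\frac1{2u}$, and therefore $\frac1p\leq K+(2u)^{-1/2}$. By~\eqref{eq:ode},
\begin{equation*}
-\frac d{du}\log w\leq K^2+\frac{\sqrt2K}{\sqrt u}+\frac1{2u}.
\end{equation*}
Integrate this from $v$ to $u$, where $0<v<u$, and use
\begin{equation*}
2\sqrt2K(\sqrt u-\sqrt v)\leq2\sqrt2K\sqrt{u-v}\leq2+K^2(u-v).
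\end{equation*}
We obtain $w(v)\leq e^2(u/v)^{1/2}e^{2K^2(u-v)}w(u)$. Hence
\begin{equation*}
\int_0^ue^{-\kappa(u-v)}w(v)\,dv\leq e^2w(u)\int_0^u(u/v)^{1/2}e^{-(u-v)}\,dv.
\end{equation*}
In the last integral the range $v\geq u/2$ contributes at most $\sqrt2$, and the range $v<u/2$ contributes at most $\sqrt2\,ue^{-u/2}\leq\sqrt2$. Since $2\sqrt2\,e^2<25$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tw:limits}]
Part (i) follows from Lemmas~\ref{lm:shift} and~\ref{lm:norm}.

Both sides of~\eqref{eq:harnack} are continuous in $\varphi,\psi\in L^2(\mu)$, so in (ii) we may take non-negative $\varphi,\psi\in C_c(\Omega)$. Let $G\geq0$ be the function associated by~\eqref{eq:corr} with $\Theta(z,z')=\varphi(z)\psi(z')$. By~\eqref{eq:tilde}, Lemma~\ref{lm:harnack} and Tonelli's theorem,
\begin{equation}\label{eq:pre}
\int_0^\infty e^{-\kappa s}\widetilde I_G(t-s)\,ds\leq25\,\widetilde I_G(t)\quad\text{for all }t\in\R.
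\end{equation}
Let $U_{t_n}\to V$. By~\eqref{eq:corr} and Lemma~\ref{lm:freeze}, $\widetilde I_G(t_n-s)\to\bar f\,\langle VU_{-s}\psi,\varphi\rangle$ for each $s\geq0$. As $\widetilde I_G$ is bounded, we may put $t=t_n$ in~\eqref{eq:pre} and pass to the limit. This gives~\eqref{eq:harnack}.
\end{proof}

\section{Von Neumann flows}\label{se:vN}
For von Neumann flows the role of convexity is played by the linear growth of the derivatives of Birkhoff sums, the mechanism used in~\cite{vN} and~\cite{FL06}.

\begin{pr}\label{pr:vN}
Let $T$ and $f$ be as in Theorem~\ref{tw:vN}. Then there is $C>0$ such that every weak limit of $T^f$ satisfies~\eqref{eq:holder}, with $E$ the whole space.
\end{pr}
\begin{proof}
Enlarge $D$ so that it contains the discontinuities of $f$. By Lemma~\ref{lm:norm} it is enough to prove~\eqref{eq:shift}. Fix $G\in\mathcal{G}_R$ and $0<s\leq1$. Put
\begin{equation*}
S=\int f'\,dm,\qquad\delta=\frac{s\bar f}{St},\qquad N=\Big\lceil\frac{t+R}{f_{\min}}\Big\rceil.
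\end{equation*}
Only the indices $n\leq N$ contribute to $I_G(t)$ and to $I_G(t-s)$. Substituting $x+\delta$ for $x$ in the first of these, we get $I_G(t)-I_G(t-s)=\int_\T\sum_{n\leq N}e_n(x)\,dx$, where
\begin{equation}\label{eq:en}
e_n(x)=G\big(x+\delta,T^n(x+\delta),t-f^{(n)}(x+\delta)\big)-G\big(x,T^nx,t-s-f^{(n)}(x)\big).
\end{equation}
For each $x$, at most $2(1+2R/f_{\min})$ of the values of $G$ which occur here are non-zero.

The closed $|\delta|$-neighbourhood of $D_N$ has measure at most $2|\delta|N\#D$. For large $t$ this is at most $C's$, where $C'$ depends only on $T$ and $f$. So this neighbourhood contributes at most $2C'(1+2R/f_{\min})\|G\|_\infty s$ to the integral. Outside it, for all $n\leq N$,
\begin{equation*}
T^n(x+\delta)=T^nx+\delta,\qquad f^{(n)}(x+\delta)-f^{(n)}(x)=\int_x^{x+\delta}(f')^{(n)}(y)\,dy.
\end{equation*}

If $g\in L^1(m)$ has zero mean, then $\frac1N\max_{n\leq N}|g^{(n)}|\to0$ in $L^1$. Indeed, this sequence tends to zero almost everywhere by the ergodic theorem, and it is dominated by $\frac1N|g|^{(N)}$, which converges in $L^1$. Apply this to $g=f'-S$ and to $g=f-\bar f$, and recall that $|\delta|N$ is bounded. By Fubini's theorem and Markov's inequality, after removing a further set of measure $o(1)$ we have, uniformly in $x$ and in $n\leq N$,
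\begin{equation*}
f^{(n)}(x+\delta)-f^{(n)}(x)=\delta nS+o(1)=s\,\frac{f^{(n)}(x)}t+o(1)\qquad(t\to+\infty).
\end{equation*}
In particular these increments are bounded. So if one of the two terms in~\eqref{eq:en} is non-zero, then $f^{(n)}(x)=t+O(1)$ and the increment is $s+o(1)$. By the uniform continuity of $G$, the sum $\sum_ne_n(x)$ is $o(1)$ uniformly on the remaining set. This proves~\eqref{eq:shift}, even with $s$ in place of $s^{1/2}$.
\end{proof}

\section{From weak limits to light and mild mixing}\label{se:final}

\subsection{Light mixing and the absence of partially rigid factors}
\begin{lm}\label{lm:light}
An ergodic flow whose weak limits all satisfy~\eqref{eq:harnack} is lightly mixing.
\end{lm}
\begin{proof}
Suppose that $\mu(A\cap T_{-t_n}B)\to0$ for some $t_n\to+\infty$. We may assume that $U_{t_n}\to V$, and then $\langle V\one_B,\one_A\rangle=0$. The function $s\mapsto\langle VU_{-s}\one_B,\one_A\rangle$ is continuous and non-negative. By~\eqref{eq:harnack} it vanishes on $[0,\infty)$. By the mean ergodic theorem its averages over $[0,L]$ tend to $\mu(A)\mu(B)$. Hence $\mu(A)\mu(B)=0$.
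\end{proof}

\begin{lm}\label{lm:factors}
An ergodic flow whose weak limits all satisfy~\eqref{eq:holder} has no non-trivial partially rigid factor.
\end{lm}
\begin{proof}
Suppose that a non-trivial factor $\mathcal{A}$ is partially rigid along $(t_n)$ with constant $u>0$. We may assume that $U_{t_n}\to V$. By Ambrose's theorem~\cite{Am}, a non-trivial ergodic flow is isomorphic to a special flow under a function bounded away from zero. Represent the factor in this way.

Fix $N\geq1$ and let $A\in\mathcal{A}$ be the strip of height $s$ over the base. If $s$ is small, the sets $T_{-js}A$, $0\leq j<N$, are pairwise disjoint. Then $\psi=\frac1N\sum_{0\leq j<N}U_{js}\one_A$ satisfies $\psi\leq1/N$, and so $V\psi\leq1/N$. By~\eqref{eq:holder},
\begin{equation*}
u\mu(A)\leq\langle V\one_A,\one_A\rangle\leq\langle V\psi,\one_A\rangle+C(Ns)^{1/2}\mu(A)\leq\Big(\frac1N+C(Ns)^{1/2}\Big)\mu(A).
\end{equation*}
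Dividing by $\mu(A)$, letting $s\to0$ and then $N\to\infty$, we get $u=0$, a contradiction.
\end{proof}

Together with Theorem~\ref{tw:limits}, these lemmas give the counterpart of Theorem~\ref{tw:main} for special flows. By Remark~\ref{uw:KOZ}, its first part strengthens~\cite[Theorem A$'$]{KOZ} under the same condition on the singularities.

\begin{tw}\label{tw:special}
Let $T$ be an IETC without periodic points, let $f$ be a roof function satisfying~\eqref{C}, and let $E$ be an ergodic component of $T^f$. Then $T^f|_E$ has no non-trivial partially rigid factor, and so it is mildly mixing. If $f$ also satisfies~\eqref{S}, then $T^f|_E$ is lightly mixing.
\end{tw}
\begin{proof}
Passing to a subsequence, we see that every weak limit of $T^f|_E$ is the restriction to $L^2(E)$ of a weak limit of $T^f$. Apply Theorem~\ref{tw:limits} and Lemmas~\ref{lm:factors} and~\ref{lm:light}.
\end{proof}

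\begin{proof}[Proof of Theorem~\ref{tw:main}]
If $M$ is orientable, combine Proposition~\ref{pr:rep} with Theorem~\ref{tw:special}. Otherwise lift the flow to the orientation double cover, where it satisfies the same assumptions. The preimage of $E$ consists of at most two ergodic components, and $\mathcal{T}|_E$ is a factor of the flow on each of them. Both conclusions pass to factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tw:vN}]
Combine Proposition~\ref{pr:vN} with Lemma~\ref{lm:factors}.
\end{proof}

\subsection{The absence of spectral self-similarities}
The rescaling of weak limits used in~\cite{FL09} and~\cite[Section 6.3]{Ku} can be applied to~\eqref{eq:holder}, because this inequality refers only to the unitary group $\{U_t\}$.

\begin{wn}\label{wn:spectral}
Consider a flow $\mathcal{T}|_E$ as in Theorem~\ref{tw:main}, or a flow as in Theorem~\ref{tw:vN}. If $\{U_t\}$ is unitarily equivalent to $\{U_{at}\}$ for some $a\notin\{-1,0,1\}$, then the flow is mixing.
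\end{wn}
\begin{proof}
Inequality~\eqref{eq:holder} passes to factors, so in all cases it holds, with one constant $C$, for all weak limits. Let $Y$ be a unitary operator with $Y^{-1}U_tY=U_{at}$. Replacing $Y$ with $Y^2$ or $Y^{-2}$, we may assume that $0<a<1$. If $U_{t_n}\to V$, then $V_k=Y^{-k}VY^k=\lim_nU_{a^kt_n}$ is also a weak limit. Hence
\begin{equation*}
\|V(U_s-I)\|=\|V_k(U_{a^ks}-I)\|\leq C|a^ks|^{1/2}\to0\quad\text{as }k\to\infty.
\end{equation*}
Thus $VU_s=V$ for all $s$. By the mean ergodic theorem $V$ is the projection onto the constants. As $V$ was an arbitrary weak limit, the flow is mixing.
\end{proof}

In particular, the smooth flows without self-similarities constructed in~\cite{Ku}, which are not mixing, have no spectral self-similarities either. In~\cite{Ku} the latter property is obtained for special flows over rotations.

\subsection{Examples}
We first explain why light mixing is the best possible conclusion.

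\begin{ex}\label{ex:partial}
Let $T$ be a rotation whose rotation number has bounded partial quotients, and let $f$ have one symmetric logarithmic singularity. Such special flows arise from smooth flows with saddle connections on surfaces of any genus at least two. They have a weak limit of the form $\int_\R U_s\,dP(s)$, where $P$ is a probability measure (see~\cite{FL03} and~\cite[Section 6.3]{Ku}). The corresponding joining is carried by the pairs of points lying on a common orbit, so it is singular with respect to $\mu\otimes\mu$. For a partially mixing flow it would dominate $u\,\mu\otimes\mu$. Hence these flows are lightly mixing and not partially mixing.
\end{ex}

Finally we construct the flow with a flat fixed point. The construction combines two classical devices. The first is that an interval whose length is a multiple of the rotation number modulo one gives rise to a coboundary. The second is to slow a flow down at a point and then straighten the invariant area by a change of chart, as in~\cite{Ka79}.

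\begin{proof}[Proof of Theorem~\ref{tw:flat}]
\emph{Step 1. The flow.} Let $\alpha=(\sqrt5-1)/2$. For $j\geq2$ put
\begin{equation*}
h_j=\tfrac12\alpha^{2j+1},\qquad\varepsilon_j=h_j/j^2,\qquad N_j=\lceil j^{-3}h_j^{-1}\rceil.
\end{equation*}
If $q_j$ is the Fibonacci number of index $2j+1$, then $2h_j\equiv q_j\alpha\pmod1$ and $2h_jq_j\leq1$. Let $\Phi$ be a smooth non-decreasing function equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Set
\begin{equation*}
\chi_j(x)=\Phi\Big(\frac{x+h_j}{\varepsilon_j}\Big)-\Phi\Big(\frac{x-h_j}{\varepsilon_j}\Big).
\end{equation*}
Then $0\leq\chi_j\leq1$ and $\int\chi_j=2h_j$. Moreover $\chi_j(x)=1$ for $|x|\leq h_j/2$, and $\chi_j(x)=0$ for $|x|\geq2h_j$.

Let $M$ be the torus obtained from $\T\times[-\frac12,\frac12]$ by gluing $(x,\frac12)$ to $(x+\alpha,-\frac12)$. We represent $x$ by a number in $[-\frac12,\frac12)$. Away from the origin define
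\begin{equation*}
W(x,y)=1+\sum_{j\geq2}\frac{N_j}{2h_j}\chi_j(x)\chi_j(y),\qquad\xi=\frac1W\frac\partial{\partial y},\qquad\omega=W\,dx\wedge dy.
\end{equation*}
The sum is locally finite there. We have $i_\xi\omega=-dx$, so $\xi$ preserves $\omega$. Off a null set, its flow is the special flow over the rotation by $\alpha$ under
\begin{equation*}
f=1+\sum_{j\geq2}N_j\chi_j.
\end{equation*}
This function is integrable because $\sum N_jh_j<\infty$. So the total area is finite and the flow is ergodic.

\emph{Step 2. An eigenfunction.} Let $g_j(x)=\exp\big(2\pi iN_j\Phi((x-h_j)/\varepsilon_j)\big)$. Since $N_j$ is an integer, $g_j=1$ outside an interval of length $2\varepsilon_j$, and we regard $g_j$ as a function on $\T$. Put $v_j(x)=\prod_{0\leq k<q_j}g_j(x+k\alpha)$. Then
\begin{equation*}
\frac{v_j(x+\alpha)}{v_j(x)}=\frac{g_j(x+2h_j)}{g_j(x)}=e^{2\pi iN_j\chi_j(x)}.
\end{equation*}
We have $v_j=1$ outside a set of measure at most $2q_j\varepsilon_j\leq j^{-2}$. By the Borel--Cantelli lemma, $v=\prod_jv_j$ is defined almost everywhere. It has modulus one and satisfies $v(x+\alpha)=e^{2\pi if(x)}v(x)$. Therefore $(x,r)\mapsto v(x)e^{2\pi ir}$ is a non-constant eigenfunction of the special flow.

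\emph{Step 3. Smoothness.} Near the origin write $(x,y)=e^{-u}(\cos\theta,\sin\theta)$, with $u$ large. Then $\omega=-B\,du\wedge d\theta$, where $B=e^{-2u}W$. The $j$-th term of $W$ vanishes unless $e^{-u}\leq3h_j$, which forces $j=O(u)$. This term is at most a constant times $j^{-3}h_j^{-2}$, and it is comparable to this number when $e^{-u}\leq h_j/2$. Since $(h_j)$ is a geometric sequence, it follows that
\begin{equation*}
C^{-1}u^{-3}\leq B(u,\theta)\leq Cu^{-3}.
\end{equation*}
Recall that $\partial_u=-x\partial_x-y\partial_y$ and $\partial_\theta=x\partial_y-y\partial_x$. So the derivatives of order $k$ of $\chi_j(x)\chi_j(y)$ with respect to $(u,\theta)$ are $O((h_j/\varepsilon_j)^k)=O(j^{2k})$. Hence every partial derivative of $B$ is bounded by a power of $u$.

Put $\bar B(u)=\int_0^{2\pi}B(u,\theta)\,d\theta$ and define new polar coordinates by
\begin{equation*}
\pi\rho^2=\int_u^\infty\bar B(u')\,du',\qquad\vartheta=\frac{2\pi}{\bar B(u)}\int_0^\theta B(u,\theta')\,d\theta'.
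\end{equation*}
This is a diffeomorphism between punctured discs, and it extends to a homeomorphism of the discs. We have $\omega=\rho\,d\rho\wedge d\vartheta$, and $\rho$ is comparable to $1/u$. Take $(\rho\cos\vartheta,\rho\sin\vartheta)$ as the chart at the origin, and keep the old charts elsewhere. In this smooth structure $M$ is still diffeomorphic to the torus, and $\omega$ is a smooth area form on all of $M$.

All derivatives of the map $(u,\theta)\mapsto(\rho,\vartheta)$ are bounded by powers of $u$. So is the reciprocal of its Jacobian, whose absolute value is $\rho/B$. Consequently all derivatives of $u$ and $\theta$ in the new chart are bounded by powers of $1/\rho$. Since $e^{-u}\leq e^{-c/\rho}$ for some $c>0$, the function $x=e^{-u}\cos\theta$ extends to a $C^\infty$ function which is flat at the origin. By the relation $i_\xi\omega=-dx$, the field $\xi$ extends to a $C^\infty$ area-preserving vector field on $M$ whose only zero is the origin. By Steps 1 and 2, its flow is ergodic and not weakly mixing.
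\end{proof}

\footnotesize
\begin{thebibliography}{99}
\bibitem{Am} W.~Ambrose, Representation of ergodic flows, \emph{Ann. of Math.} 42 (1941), 723--739.
\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, \emph{Singularities of Differentiable Maps}, Vols.~I and II, Birkh\"auser, 1985 and 1988.
\bibitem{CW} J.~Chaika, A.~Wright, A smooth mixing flow on a surface with nondegenerate fixed points, \emph{J. Amer. Math. Soc.} 32 (2019), 81--117.
\bibitem{FKZ} B.~Fayad, A.~Kanigowski, R.~Zelada, A non-mixing Arnold flow on a surface, arXiv:2308.01247.
\bibitem{FKU} K.~Fr\k{a}czek, A.~Kanigowski, C.~Ulcigrai, Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus, arXiv:2505.13193.
\bibitem{FL03} K.~Fr\k{a}czek, M.~Lema\'nczyk, On symmetric logarithm and some old examples in smooth ergodic theory, \emph{Fund. Math.} 180 (2003), 241--255.
\bibitem{FL05} K.~Fr\k{a}czek, M.~Lema\'nczyk, On disjointness properties of some smooth flows, \emph{Fund. Math.} 185 (2005), 117--142.
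\bibitem{FL06} K.~Fr\k{a}czek, M.~Lema\'nczyk, On mild mixing of special flows over irrational rotations under piecewise smooth functions, \emph{Ergodic Theory Dynam. Systems} 26 (2006), 719--738.
\bibitem{FL09} K.~Fr\k{a}czek, M.~Lema\'nczyk, On the self-similarity problem for ergodic flows, \emph{Proc. London Math. Soc.} 99 (2009), 658--696.
\bibitem{FK} N.~A.~Friedman, J.~L.~King, Rank one lightly mixing, \emph{Israel J. Math.} 73 (1991), 281--288.
\bibitem{FW} H.~Furstenberg, B.~Weiss, The finite multipliers of infinite ergodic transformations, in: \emph{Lecture Notes in Math.} 668, Springer, 1978, 127--132.
\bibitem{KK} A.~Kanigowski, J.~Ku\l{}aga-Przymus, Ratner's property and mild mixing for smooth flows on surfaces, \emph{Ergodic Theory Dynam. Systems} 36 (2016), 2512--2537.
\bibitem{KOZ} A.~Kanigowski, A.~Okunev, R.~Zelada, Weak mixing for area preserving flows on surfaces, arXiv:2602.15719.
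\bibitem{Ka73} A.~B.~Katok, Invariant measures of flows on oriented surfaces, \emph{Soviet Math. Dokl.} 14 (1973), 1104--1108.
\bibitem{Ka79} A.~Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} 110 (1979), 529--547.
\bibitem{Ko} A.~V.~Kochergin, Mixing in special flows over a shifting of segments and in smooth flows on surfaces, \emph{Mat. Sb.} 96 (1975), 471--502.
\bibitem{Ku} J.~Ku\l{}aga, On the self-similarity problem for smooth flows on orientable surfaces, \emph{Ergodic Theory Dynam. Systems} 32 (2012), 1615--1660; arXiv:1011.6166.
\bibitem{NN} Yu.~Nesterov, A.~Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}, SIAM, 1994.
\bibitem{vN} J.~von Neumann, Zur Operatorenmethode in der klassischen Mechanik, \emph{Ann. of Math.} 33 (1932), 587--642.
\bibitem{NZ} I.~Nikolaev, E.~Zhuzhoma, \emph{Flows on 2-dimensional Manifolds}, Lecture Notes in Math. 1705, Springer, 1999.
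\bibitem{Ra} D.~Ravotti, Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces, \emph{Ann. Henri Poincar\'e} 18 (2017), 3815--3861.
\bibitem{SK} Ya.~G.~Sinai, K.~M.~Khanin, Mixing for some classes of special flows over rotations of the circle, \emph{Funct. Anal. Appl.} 26 (1992), 155--169.
\bibitem{Ul07} C.~Ulcigrai, Mixing of asymmetric logarithmic suspension flows over interval exchange transformations, \emph{Ergodic Theory Dynam. Systems} 27 (2007), 991--1035.
\bibitem{Ul09} C.~Ulcigrai, Weak mixing for logarithmic flows over interval exchange transformations, \emph{J. Mod. Dyn.} 3 (2009), 35--49.
\bibitem{Ul11} C.~Ulcigrai, Absence of mixing in area-preserving flows on surfaces, \emph{Ann. of Math.} 173 (2011), 1743--1778.
\end{thebibliography}

\end{document}
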